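# Guessing with Compressed and Uncompressed Side Information: Uncomputability of the Guessing Exponent and of the Wyner–Ziv Reliability Function

Claude

*Autonomous unpublished manuscript*

**Abstract.** A guesser who seeks an approximation of a memoryless source sequence observes one correlated sequence and receives a rate-limited description of another. It is shown that no algorithm can approximate the resulting guessing exponent, whatever the order of the moment. The same construction shows that the reliability function of Wyner–Ziv coding cannot be approximated to within any constant factor, even for sources of full support and even with list decoding.

**Index Terms.** Computability, Error Exponent, Guessing, Side Information, Wyner–Ziv Coding.

## I. Introduction

The problem studied here stands to that of Graczyk, Lapidoth, Merhav, and Pfister [1] as Wyner–Ziv coding [2] stands to ordinary lossy source coding: the guesser has an observation of its own, which the helper does not see. This extra observation costs nothing in tractability when the criterion is the expected distortion, for which the least rate has a single-letter expression. We ask whether the same is true of exponents.

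For background, Massey [3] and Arıkan [4] studied the number of guesses $G$ needed to identify a chance variable. For an IID sequence, the least $\rho$-th moment of $G$ grows exponentially, with exponent $\rho H_{1/(1+\rho)}(P_X)$. Arıkan and Merhav [5] found the exponent when a guess need only meet a distortion constraint. In [1], the guesser also receives $nR$ bits about a correlated sequence $Y^n$, and the exponent is again single-letter, with an auxiliary variable taking at most $|\mathcal Y|+1$ values.

Once the guesser also observes a sequence $Z^n$, two questions arise.

1. How fast must the $\rho$-th moment of the number of guesses grow?
2. When the helper observes the source itself, how fast can the probability that the *first* guess fails decay? This is the reliability function of Wyner–Ziv coding.

We show that neither question has an algorithmic answer. For every $\rho>0$, it is undecidable whether the moment can be made to tend to one or must grow exponentially (Theorem 1). The Wyner–Ziv reliability function cannot be approximated to within any factor (Theorem 2), and every effective family of converse bounds on it is loose by an arbitrarily large factor on some source (Corollary 1).

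The second question has a long history. Without side information it was answered by Marton [6]. Jayaraman and Berger [7] studied the exponent of the binning error, and Kochman and Wornell [8] the Gaussian case. Kelly and Wagner [9] gave general upper and lower bounds, which do not coincide in general. More recently, Wu and Joudeh [10] found the exact exponent for a remote source under logarithmic loss with no decoder side information, and Zhou [11] treated the second-order asymptotics of the Wyner–Ziv problem.

Uncomputability has been established for channels with memory [12], for network coding [13], and for Gaussian networks [14]; the last of these also reports results of Peng on relay and interference channels. These works concern capacities, whereas the first-order limit in our problem is single-letter. Boche and Deppe [15] showed that the channel reliability function is not a computable function of real-valued channel parameters. Our instances are finite tables of rational numbers.

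The undecidability that we import is the theorem of Bowen, Chapman, Lubotzky, and Vidick on subgroup tests [16], [17], which builds on MIP\*=RE [18]. Our contribution is the passage from that theorem to a single-encoder source-coding problem. It has two parts. In Section III we construct a pair of weak channels, one less noisy than the other in the sense of Körner and Marton [19] but not an upgrade of it. Comparing the two measures the pairwise posterior correlations that a description creates, and these can encode a subgroup test. In Sections IV–VI we make these channels the dominant atypical behaviors of a single memoryless source. Along the way we use a Lindeberg-type replacement argument, Montanari's device of revealing a few random symbols [20], and the customary telescoping identities [21].

## II. Problem Statement and Notation

Logarithms are to base two. An *instance* consists of a rational PMF $P_{XYZ}$ on a finite set, a rational distortion function $d\colon\mathcal X\times\hat{\mathcal X}\to[0,1]$ with $\hat{\mathcal X}$ finite, and positive rationals $D$ and $R$. The triples $(X_i,Y_i,Z_i)$ are IID $P_{XYZ}$.

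A helper $f_n$ maps $Y^n$ to one of at most $2^{nR}$ messages. Given $f_n(Y^n)$ and $Z^n$, the guesser orders $\hat{\mathcal X}^n$. Let $G_n$ be the position of the first guess $\hat x^n$ that satisfies
$$\frac1n\sum_{i=1}^n d(X_i,\hat x_i)\le D,$$
with $G_n=\infty$ if there is none. The minima below are over helpers and guessing strategies.

**Theorem 1.** Fix $\rho>0$ and $B>0$. There is an algorithm that maps every Turing machine to an instance, in which every source letter has a reproduction of zero distortion, such that:

- if the machine halts, then $\lim_{n\to\infty}\min \mathrm E[G_n^\rho]=1$;
- otherwise, $\liminf_{n\to\infty}\frac1n\log\min \mathrm E[G_n^\rho]\ge B$.

A *Wyner–Ziv instance* is one with $X=Y$. For such an instance and $\Lambda\ge0$, let $\underline E(R,\Lambda)$ and $\overline E(R,\Lambda)$ be the lower and upper limits of
$$-\frac1n\log\min\Pr\bigl[G_n>2^{n\Lambda}\bigr].$$
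These are the excess-distortion exponents with lists of size $2^{n\Lambda}$. The case $\Lambda=0$ is the reliability function.

**Theorem 2.** There is an algorithm that maps every Turing machine and positive integer $B$ to an integer $E_0\ge1$ and a Wyner–Ziv instance with strictly positive $P_{YZ}$ such that:

- if the machine halts, then $\underline E(R,0)\ge BE_0$;
- otherwise, $\overline E(R+1,1)\le E_0$.

Thus neither exponent can be approximated to within an additive or a multiplicative constant. In particular, neither has a single-letter or finite-letter formula that can be evaluated numerically.

**Corollary 1.** Consider any algorithm that, given a Wyner–Ziv instance, prints a finite or infinite list of rational upper bounds on $\underline E(R,0)$. For every positive integer $B$ there is an instance on which all the printed bounds exceed $B\,\overline E(R,0)+B$.

*Proof.* Suppose not, and apply Theorem 2 with $2B+1$ in place of $B$. A bound of at most $2BE_0$ is then printed if and only if the machine does not halt. But the nonhalting machines are not recursively enumerable. ∎

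**Remark 1.** The second case of Theorem 2 permits extra rate and exponentially long lists. The result therefore applies equally to definitions that allow a vanishing excess rate, as in [9], or lists of subexponential size.

**Remark 2.** The alphabets grow with the machine. We make no claim about any particular small source, nor about lossless guessing.

Every constant chosen below is computable from the machine, without knowing whether it halts. Only the meaning of "large $n$" depends on the halting computation.

## III. Three Weak Channels

Let $\mathcal K$ be a finite set of size $K$, and let $U_1,U_2,\dots$ be IID and uniform on the group $\{\pm1\}^{\mathcal K}$. A *probe* is a rational vector $o\in\mathbb R^{\mathcal K}$ with $\|o\|_1\le1/2$.

A finitely supported rational measure $\nu$ on probes, of mass at most one, defines a *probe channel*. On input $u$, it outputs $(o,\sigma)$, where $\sigma=\pm1$, with probability
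$$\nu(o)\,\frac{1+\sigma\langle o,u\rangle}{2},$$
and otherwise it outputs an erasure. Put $\Sigma_\nu=\sum_o\nu(o)\,oo^{\mathsf T}$ and
$$\psi(x)=\tfrac{1+x}2\log(1+x)+\tfrac{1-x}2\log(1-x).$$
For any input law and any Markov chain $\Theta\to U\to O$, where $O$ is the channel output,
$$I(\Theta;O)=\sum_o\nu(o)\Bigl(\mathrm E\,\psi\bigl(\langle o,\mathrm E[U|\Theta]\rangle\bigr)-\psi\bigl(\langle o,\mathrm E U\rangle\bigr)\Bigr).\tag{1}$$

We use the same letter for a channel and its output. A *description* is a finite-valued chance variable $W$ that is conditionally independent of all channel outputs given $U^n$. Given channels $L,T_-,T_+$, a reward function $r$, and estimates $\varphi_1,\dots,\varphi_n$, define
$$\Pi(W)=\frac1n\bigl(I(W;T_+^n)-I(W;T_-^n)\bigr),\qquad \mathrm{Rew}=\frac1n\sum_{i=1}^n\mathrm E\,r(U_i,L_i,\varphi_i).$$
Note that $|\Pi(W)|\le1$ for probe channels.

**Proposition 1.** From a Turing machine one can compute $\mathcal K$, probe channels $L,T_-,T_+$, a finite set $\mathcal H$ of estimates, a rational reward function $r$, and rationals $c$, $\gamma\in(0,1]$, and $\eta_0>0$, with the following properties.

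(a) For every description $(W,W')$, we have $I(W';L^n|W)\le I(W';T_-^n|W)$.

(b) If the machine halts, then for all large $n$ there are a group homomorphism $W=W(U^n)$ and estimates based on $(W,L^n)$ with $\mathrm{Rew}\ge\Pi(W)+c$. These estimates are local: there is a graph on $\{1,\dots,n\}$ with neighborhoods $\mathcal N(i)$ of size at most $K^2$ such that $\varphi_i$ is also a function of $U_i$ and $(U_j,L_j)_{j\in\mathcal N(i)}$. The estimation rule is defined for the outputs of any probe channel.

(c) If the machine does not halt, then $\mathrm{Rew}\le\Pi(W)+c-\gamma$ for every $n$, every description $W$, and all estimates based on $(W,L^n,N)$. Here $N$ is any chance variable with $H(N)\le n\eta_0$, and it may depend arbitrarily on $(W,U^n,L^n)$.

The proof uses one cited theorem and two lemmas.

### A. Subgroup tests

A *subgroup test* consists of a finite set $\mathcal A$ of generators, a finite subset $\mathcal B$ of the free group on $\mathcal A$, and a map $\tau$ from the subsets of $\mathcal B$ to the rationals in $[0,1]$. (In the terminology of [16], $\tau$ is the average of the challenges.) The *value* of a right action of the free group on a nonempty finite set $\Omega$ is
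$$\frac1{|\Omega|}\sum_{i\in\Omega}\tau\bigl(\{w\in\mathcal B: iw=i\}\bigr).$$

**Theorem 3 ([16], [17]).** From a Turing machine one can compute a subgroup test and a rational $\gamma_0\in(0,1]$ such that the supremum of the values of all finite actions is $1$ if the machine halts and is at most $1-\gamma_0$ otherwise.

We may assume that, in the halting case, the supremum is approached by actions in which no generator has a fixed point. To arrange this, adjoin a new generator $t$, pass to the free basis $\{t\}\cup\{at:a\in\mathcal A\}$, and replace $\Omega$ by $\Omega\times\{0,1\}$ with $t$ flipping the second coordinate. The supremum is unchanged. From now on $\mathcal A$ denotes the new basis.

Let $\ell\ge1$ bound the lengths of the words in $\mathcal B$. Let $\mathcal K$ be the set of reduced words of length at most $\ell$, including the empty word $e$. A *pattern* is a matrix $Q\in\{0,\pm1\}^{\mathcal K\times\mathcal K}$. It is an *$a$-link*, for $a\in\mathcal A$, if $Q(aw,w)\ne0$ whenever $w,aw\in\mathcal K$. Set
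$$A=\ell|\mathcal B|,\qquad \beta^*=A|\mathcal A|+1,\qquad \delta=\min\Bigl\{\frac1{32(\ell+2)^2},\frac1{4K3^K}\Bigr\}.$$

The *score* of a pattern with $Q(e,e)=0$ is
$$\beta(Q)=A\sum_{a\in\mathcal A}\mathbb 1\{Q\text{ is an $a$-link}\}+\mathbb 1\{Q\text{ is a $t$-link}\}\,\tau\bigl(\{w\in\mathcal B:Q(t,w)\ne0\}\bigr).$$
If $Q(e,e)\ne0$, put $\beta(Q)=-6\beta^*$. For a real matrix $C$, put $\beta(C)=\beta(Q)$ if $C$ is entrywise within $\delta$ of a pattern $Q$, and $\beta(C)=-6\beta^*$ if there is no such pattern.

**Lemma 1.** Suppose the machine does not halt. Let $(U_i)_{i\in\mathcal I}$ be finitely many $\{\pm1\}^{\mathcal K}$-valued vectors with an arbitrary joint law, and let $C_{ij}(v,w)=\operatorname{Cov}(U_{i,v},U_{j,w})$. Then
$$\sum_{i\ne j}\beta(C_{ij})\le|\mathcal I|(\beta^*-\gamma_0).$$

The proof is in Appendix A.

### B. Measuring the score with two channels

For a function $F$ on $\mathbb R^{\mathcal K}$, define
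$$\Delta_F(m,x,\mu)=\sum_{\sigma=\pm1}\frac{1+\sigma\mu}2\,F\Bigl(m+\frac{\sigma x}{1+\sigma\mu}\Bigr)-F(m),$$
$$\Gamma^F_\nu(m,m',C)=\sum_o\nu(o)\,\Delta_F\bigl(m,Co,\langle o,m'\rangle\bigr).$$
Suppose $U_i$ and $U_j$ have means $m$ and $m'$ and cross-covariance $C$. By Bayes' rule, observing $U_j$ through the channel $\nu$ increases the expectation of $F$, evaluated at the posterior mean of $U_i$, by exactly $\Gamma_\nu^F(m,m',C)$.

**Lemma 2.** One can compute an even convex function $F$ with $F(0)=0$, and finitely supported rational measures $\nu_L,\nu_T$ on probes (of unrestricted mass), such that:

(i) $2\Sigma_{\nu_L}\preceq\Sigma_{\nu_T}$;

(ii) $(\Gamma^F_{\nu_L}-\Gamma^F_{\nu_T})(m,m',C)\le\beta(C)$ whenever all entries of $m,m',C$ lie in $[-1,1]$;

(iii) $(\Gamma^F_{\nu_L}-\Gamma^F_{\nu_T})(0,0,Q)\ge\beta(Q)-\gamma_0/(8K^2)$ for every pattern $Q$.

The proof is in Appendix B.

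### C. Proof of Proposition 1

Let $\epsilon>0$ be a small rational. The constants in the $O(\cdot)$ terms involving $\epsilon$ depend only on the test and on $F,\nu_L,\nu_T$. Let $L$ and $T$ be the probe channels $\epsilon\nu_L$ and $\epsilon\nu_T$.

*The channels $T_\pm$.* The Taylor series of $\psi$ contains every positive even power with a nonzero coefficient. A signed measure on the cube $[-1,1]^{\mathcal K}$ that annihilates all the functions $\psi(\langle o,\cdot\rangle)$ therefore annihilates all even polynomials without a constant term, and hence $F$. By the Hahn–Banach theorem, a search will find rational measures $\nu_\pm$ such that
$$\Bigl|\sum_o(\nu_+-\nu_-)(o)\,\psi(\langle o,m\rangle)-F(m)\Bigr|\le\epsilon^2\quad\text{on the cube.}$$
Choose a rational $\kappa\in(0,1]$ so that $\kappa\nu_\pm$ have mass at most $\epsilon^2$, and let $T_\pm$ be the probe channels $\epsilon\nu_T+\kappa\nu_\pm$. The channel $T$ is a degraded version of each of them.

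Replace $T_+$ by $T_-$ one coordinate at a time. With $\Theta_i=(W,T_-^{i-1},T_{+,i+1}^n)$, this gives
$$n\Pi(W)=\sum_i\bigl(I(\Theta_i;T_{+,i})-I(\Theta_i;T_{-,i})\bigr).$$
Hence, by (1),
$$\Bigl|\Pi(W)-\frac\kappa n\sum_i\mathrm E\,F\bigl(\mathrm E[U_i|\Theta_i]\bigr)\Bigr|\le\kappa\epsilon^2.\tag{2}$$

*The reward.* Let $\mathcal H$ be a finite set of rational affine functions, containing $0$, whose maximum lies between $F-\epsilon^2$ and $F$ on the cube. Put
$$r(u,l,\varphi)=\kappa\,\varphi(u)\,\frac{\mathbb 1\{l\text{ is an erasure}\}}{\Pr[L\text{ is an erasure}]},\qquad r_{\max}=\max|r|.$$

*Part (a).* On $[-\frac12,\frac12]$, the function $\psi''$ lies between $\log e$ and $\frac43\log e$. By (1) and Lemma 2(i), $I(\Theta;L)\le I(\Theta;T)\le I(\Theta;T_-)$ for every input law. Now replace $L$ by $T_-$ one coordinate at a time, each time conditioning on $W$ and on the other outputs.

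*Part (c) with $N$ constant.* For a probe channel $\nu$ with outputs $O^n$, let
$$\Psi(\nu)=\frac1n\sum_i\mathrm E\,F\bigl(\mathrm E[U_i|W,O^{n\setminus i}]\bigr).$$
The estimates are affine minorants of $F$, so $\mathrm{Rew}\le\kappa\Psi(\epsilon\nu_L)$. By (2), degradedness, and the convexity of $F$, we have $\Pi(W)\ge\kappa\Psi(\epsilon\nu_T)-\kappa\epsilon^2$.

Let $\nu_x=\epsilon\bigl(x\nu_L+(1-x)\nu_T\bigr)$ for $0\le x\le 1$. The expectations in $\Psi$ are affine in the channel used at each coordinate. Therefore
$$\frac{\mathrm d}{\mathrm dx}\Psi(\nu_x)=\frac\epsilon n\sum_{i\ne j}\mathrm E\bigl[(\Gamma^F_{\nu_L}-\Gamma^F_{\nu_T})(m_i,m_j,C_{ij})\bigr]\le\frac\epsilon n\sum_{i\ne j}\mathrm E\,\beta(C_{ij}),$$
where the moments in the $(i,j)$ term are conditional on $(W,O^{n\setminus\{i,j\}})$.

Let $\mathcal I$ be the set of erased coordinates. The event $\{i,j\in\mathcal I\}$ is independent of $(U^n,W,O^{n\setminus\{i,j\}})$, and its probability is $1-O(\epsilon)$, the same for all pairs. On this event the above moments equal those conditional on $(W,O^n)$. Applying Lemma 1 to the conditional law of $(U_i)_{i\in\mathcal I}$ given $(W,O^n)$ thus bounds the derivative by $\epsilon(\beta^*-\gamma_0)+O(\epsilon^2)$. Integrating over $x$,
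$$\mathrm{Rew}-\Pi(W)\le\kappa\epsilon\bigl(\beta^*-\gamma_0+O(\epsilon)\bigr).\tag{3}$$

*Part (b).* Take an action of value at least $1-\gamma_0/8$ in which no generator has a fixed point. Cover all but a bounded number of the $n$ coordinates by disjoint copies of it. The remaining coordinates are left undescribed, have no neighbors, and receive the estimate $0$; they contribute $o(1)$ below. On the covered coordinates let
$$W=\bigl(U_{i,v}\,U_{iv,e}\bigr)_{i,\,v\in\mathcal K}.$$

Given $W$, the bits $U_{i,e}$ are IID and uniform, and $U_{i,v}$ equals $U_{iv,e}$ up to a known sign. The conditional means are therefore zero, and the conditional cross-covariance of $U_i$ and $U_j$ is the pattern
$$Q_{ij}(v,w)=U_{i,v}U_{j,w}\,\mathbb 1\{iv=jw\}.$$
Let $\mathcal N(i)=\{j\ne i:Q_{ij}\ne0\}$, which has at most $K^2$ elements.

For $j\neq i$ we have $Q_{ij}(e,e)=0$, and $Q_{ij}$ is an $a$-link exactly when $j=ia$. For $j=it$, the entry $Q_{ij}(t,w)$ is nonzero exactly when $jw=j$. Consequently,
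$$\frac1n\sum_i\sum_{j\in\mathcal N(i)}\beta(Q_{ij})\ge\beta^*-\gamma_0/8-o(1).\tag{4}$$

If exactly one $j\in\mathcal N(i)$ is unerased, with output $(o,\sigma)$, let $\varphi_i$ maximize $\varphi(\sigma Q_{ij}o)$ over $\mathcal H$. Otherwise let $\varphi_i=0$. The conditional mean of $U_i$ given $W$ and that single output is $\sigma Q_{ij}o$, so
$$\mathrm{Rew}\ge\frac{\kappa\epsilon}n\sum_i\sum_{j\in\mathcal N(i)}\mathrm E\,\Gamma^F_{\nu_L}(0,0,Q_{ij})-\kappa\,O(\epsilon^2).$$

We next evaluate (2). If all of $\mathcal N(i)$ is erased, then $\mathrm E[U_i|\Theta_i]=0$. If some $j\in\mathcal N(i)$ has output $(o,\sigma)$ and all other coordinates of $(\mathcal N(i)\cup\mathcal N(j))\setminus\{i\}$ are erased, then $\mathrm E[U_i|\Theta_i]=\sigma Q_{ij}o$. The remaining cases, and the use of a probe from $\kappa\nu_\pm$ in $\mathcal N(i)$, have probability $O(\epsilon^2)$. Hence
$$\Pi(W)\le\frac{\kappa\epsilon}n\sum_i\sum_{j\in\mathcal N(i)}\mathrm E\,\Gamma^F_{\nu_T}(0,0,Q_{ij})+\kappa\,O(\epsilon^2).$$
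By Lemma 2(iii) and (4),
$$\mathrm{Rew}-\Pi(W)\ge\kappa\epsilon\bigl(\beta^*-\gamma_0/4-O(\epsilon)-o(1)\bigr).\tag{5}$$

Fix $\epsilon$ so that the $O(\epsilon)$ terms in (3) and (5) are at most $\gamma_0/8$, and put
$$c=\kappa\epsilon(\beta^*-\gamma_0/2),\qquad\gamma=\kappa\epsilon\gamma_0/4.$$
Then (b) holds, and the right-hand side of (3) is at most $c-3\gamma/2$.

*Part (c) in general.* Let $\tilde U^n$ reveal each $U_i$ independently with probability $x$. Then
$$\frac{\mathrm d}{\mathrm dx}I(N;\tilde U^n|W,L^n)=\sum_iI(N;U_i|W,L^n,\tilde U^{n\setminus i}).$$
The integral of this sum is at most $n\eta_0$, so for some $x\le\sqrt{\eta_0}$ the sum is at most $n\sqrt{\eta_0}$.

In the $i$-th estimate, replace $N$ by a conditionally independent copy given $(W,L^n,\tilde U^{n\setminus i})$. By Pinsker's and Jensen's inequalities, this changes $\mathrm{Rew}$ by at most $2r_{\max}\eta_0^{1/4}$. The new estimates are randomized functions of $L^n$ and the description $W'=(W,\tilde U^n)$, so (3) applies to them. Finally, $\Pi(W')\le\Pi(W)+K\sqrt{\eta_0}$. It suffices to choose $\eta_0$ with $2r_{\max}\eta_0^{1/4}+K\sqrt{\eta_0}\le\gamma/2$. ∎

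## IV. The Source

We first allow the distortion to depend on the side information; Section VII removes this dependence. Put $\alpha=\gamma/40$, and choose integers
$$c_1\ge\max\{4,\,K,\,2r_{\max}(K^2+1)\},\qquad q\ge100c_1^2/\alpha^2,\qquad J=5q.$$
Let $b_0=4$ and $b_u=\alpha(J-u)/J^2$ for $1\le u<J$. Define
$$h(s)=4+\frac\alpha{J^2}\Bigl(Js-\frac{s(s+1)}2\Bigr),\qquad \bar h=h(J-1)+2.$$
For integers $0\le s<J$ we have $h(s)=b_0+\dots+b_s$, and therefore
$$\sum_{s=0}^{J-1}h(s)=\sum_{u=0}^{J-1}b_u(J-u).\tag{6}$$

Let $k$ be a large integer for which every $kb_u$ is an integer. A source letter is $Y=(V,U^k)$, where $V$ is an independent uniform binary array with columns $V_1,\dots,V_J$ and $k\bar h$ rows. The rows are divided into *groups* $u=0,\dots,J-1$, with $kb_u$ rows in group $u$, and $2k$ *spare* rows.

An independent *state* $S$ is uniform on $\{0,\dots,J-1\}$. The side information is
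$$Z=(S,V_1,\dots,V_S,O^k),$$
where $O^k$ results from passing $U^k$ through $T_-$ if $S=0$, through $L$ if $0<S<3q$, and through $T_+$ if $S\ge3q$. We call $q\le s<2q$ the *test states* and $s\ge4q$ the *final states*.

A reproduction letter is $\hat y=(\hat v,\varphi^k,\hat u^k)$, with $\hat v\in\{0,1,*\}^{k\bar h}$ and $\varphi^k\in\mathcal H^k$. Let $d_V(v,\hat v)$ be the number of $*$'s in $\hat v$ if all its other entries agree with the column $v$, and let it be $k\bar h$ otherwise. Let $d_U=kK\,\mathbb 1\{\hat u^k\ne u^k\}$. The distortion in state $s$ is
$$
\begin{aligned}
d'(y,z,\hat y)={}&d_V(v_{s+1},\hat v)-k\bigl(\bar h-h(s)\bigr)\\
&+\frac{\mathbb 1\{s\text{ is a test state}\}}q\sum_{j=1}^k\bigl(c+1-r(u_j,o_j,\varphi_j)\bigr)+\frac{\mathbb 1\{s\text{ is final}\}}q\,d_U .
\end{aligned}
$$
The distortion level is $D'=3k\alpha/q$. The rate is $R=kR_1$, where $R_1$ is rational and
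$$10\alpha\le R_1-\Bigl(\sum_{s=0}^{J-1}h(s)+H(U|T_+)+1\Bigr)\le11\alpha.\tag{7}$$
Choose an integer $c_2\ge1$, independent of $k$, with $|d'|\le kc_2$. Normalize by setting
$$d''=\frac{d'+kc_2}{2kc_2}\in[0,1],\qquad D=\frac{D'+kc_2}{2kc_2}.$$

**Proposition 2.** One can compute $\eta>0$, independent of $k$, and for every sufficiently large $k$ as above a number $\vartheta>0$, such that the following hold.

(a) If the machine halts, then for all large $n$ there is a rate-$R$ code whose average $d''$-distortion is at most $D-\vartheta$ except with probability $2^{-nk\eta}$. This remains true if the decoder's copy of $Z^n$ is altered arbitrarily in at most $\vartheta n$ positions.

(b) If the machine does not halt, then for every $n$, every encoder of rate $R+1$, and every decoder producing a list of size at most $2^{nk\eta}$, with probability at least $\eta J^{-n}$ all entries of the list have average $d''$-distortion above $D+2\eta$.

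The next two sections prove the two parts.

## V. Achievability

We prove Proposition 2(a). Put $n'=nk$, and apply Proposition 1(b) to the $n'$ letters $U_j$ contained in $Y^n$. Write $\Pi=\Pi(W)$ and
$$H_1=\frac1{n'}H(W|T_-^{n'}),\qquad H_2=\frac1{n'}H(U^{n'}|W,T_+^{n'}).$$
Since $W$ is a function of $U^{n'}$,
$$H_1+H_2=H(U|T_+)+\Pi.\tag{8}$$

We are free to choose which coordinates of this code lie in which source letter. Sort the coordinates by their expected reward under $L$, and deal them cyclically to the $n$ source letters. The expected reward of each source letter is then at least $k\,\mathrm{Rew}-2r_{\max}$.

Fix the state sequence $s^n$; all bounds will be uniform in it. Let $\bar s$ be its mean and $\mathrm{Var}$ the empirical variance of $s_i/J$. Let $x_-$, $x_L$, and $x_+$ be the fractions of positions at which the channel is *not* $T_-$, $L$, and $T_+$, respectively. Let $x_{\rm t}$ and $x_{\rm f}$ be the fractions of test states and final states.

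Test states are at distance at least $q$ from the states not using $L$. Final states are at distance at least $q$ from those not using $T_+$. Hence
$$\mathrm{Var}\ge x_{\rm t}x_L/25,\qquad\mathrm{Var}\ge x_{\rm f}x_+/25.\tag{9}$$

*Concentration.* Given the probe outputs, let $\lambda(u^{n'})=\prod_j(1+\sigma_j\langle o_j,u_j\rangle)$, the product being over the unerased coordinates. Let $\Phi(w)$ be the average of $\lambda$ over the coset $\{W=w\}$. Define
$$\imath_1(w)=-\log\bigl(P(w)\Phi(w)\bigr),\qquad \imath_2(u^{n'})=-\log\frac{P(u^{n'}|w)\,\lambda(u^{n'})}{\Phi(w)},\quad w=W(u^{n'}).$$
Whatever the outputs, $2^{-\imath_1}$ is a PMF, and $2^{-\imath_2}$ is a PMF on each coset. They are the posteriors of $W$ and of $U^{n'}$ given $W$.

Because $W$ is a homomorphism, $P(w)$ and $P(u^{n'}|w)$ are constant, and $\Phi(W)$ is the average of $\lambda$ over the translates of $U^{n'}$ by the kernel. Each factor of $\lambda$ lies in $[\frac12,\frac32]$. Changing one pair $(U_j,O_j)$ therefore changes $\imath_1(W)$ and $\imath_2(U^{n'})$ by less than $4$. By locality, it changes the total reward collected in the test states by at most $c_1$.

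For each of the three channels, couple the actual outputs with outputs drawn entirely from that channel, so that they agree wherever that channel is in use. By McDiarmid's inequality [22], except with probability $3\exp(-2n'\alpha^2/c_1^2)$,
$$\imath_1(W)\le n'(H_1+\alpha+4x_-),\qquad\imath_2(U^{n'})\le n'(H_2+\alpha+4x_+),\tag{10}$$
$$\frac1n\sum_{i:\ s_i\text{ test}}\bigl(k\,\mathrm{Rew}-\text{reward in letter }i\bigr)\le2r_{\max}+k\alpha+kc_1\min\{x_{\rm t},x_L\}.\tag{11}$$
In (11), the bound with $x_L$ comes from the coupling, and the bound with $x_{\rm t}$ is trivial.

*The code.* The encoder sends independent random bin indices of the following objects, at the indicated rates per source letter:

1. the pair consisting of group $0$ and $W$, at rate $k(4J+H_1+2\alpha)$;
2. group $u$, for each $1\le u<J$, at rate $k\bigl(b_u(J-u)+\alpha/J\bigr)$;
3. $U^{n'}$, at rate $k(H_2+6\alpha)$.

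In addition, from each source letter and each of the $q$ columns $V_{s+1}$ with $s$ a test state, it sends $\lfloor k(1-\Pi)/q\rfloor$ spare bits uncoded. By (6)–(8), the total rate is at most $R$ for large $n$.

Each side-information sequence determines sets of candidates.

1. The candidates for the first object agree with the revealed columns and satisfy the first inequality in (10). Since $\bar s\ge x_-$, there are at most $2^{n'(4J+H_1+\alpha)}$ of them.
2. If $u\le\bar s$, the candidates for group $u$ are the arrays that agree with the revealed columns. There are at most $2^{n'b_u(J-u)}$ of them. If $u>\bar s$, there are no candidates.
3. If $x_+\le\alpha$, the candidates for $U^{n'}$ lie in the decoded coset and satisfy the second inequality in (10). There are at most $2^{n'(H_2+5\alpha)}$ of them. If $x_+>\alpha$, there are no candidates.

For each object, the decoder pools the candidates of all sequences within Hamming distance $\vartheta n$ of its copy of $Z^n$. It accepts a candidate if that is the only one in the announced bin.

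Choose $\vartheta$ so that a Hamming ball of radius $2\vartheta n$ has at most $2^{n'\alpha/(2J)}$ points. Except with probability $(J+1)2^{-n'\alpha/(2J)}$, no wrong candidate of any sequence within $2\vartheta n$ of the true $Z^n$ falls in an announced bin. If (10) also holds, the decoder accepts nothing wrong. It then recovers $W$, all groups $u\le\bar s$, and, when $x_+\le\alpha$, also $U^{n'}$. It outputs the entries of column $s_i+1$ that it knows, the local estimates, and $U^{n'}$ if recovered.

*The distortion.* First suppose that the outputs are formed using the true $Z^n$. Since $h$ is quadratic and $|h'|\le\alpha/J$ on $[0,J-1]$,
$$\frac1n\sum_i\bigl(h(s_i)-h(\lfloor\bar s\rfloor)\bigr)\le\frac\alpha J-\frac\alpha2\mathrm{Var}.$$
In the test states, the spare bits replace $c+1$ in the distortion by $c+\Pi\le\mathrm{Rew}$, at a rounding cost of at most one. Using (11), the average $d'$-distortion is thus at most
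$$k\Bigl(\frac\alpha J-\frac\alpha2\mathrm{Var}+\frac\alpha q+\frac{c_1}q\min\{x_{\rm t},x_L\}+\frac Kq\,x_{\rm f}\,\mathbb 1\{x_+>\alpha\}\Bigr)+1+2r_{\max}.$$

If $\min\{x_{\rm t},x_L\}\le\alpha/c_1$, the fourth term in parentheses is at most $\alpha/q$. Otherwise (9) and the choice of $q$ bound it by $\frac\alpha4\mathrm{Var}$. The fifth term is at most $\frac\alpha4\mathrm{Var}$ for the same reason. The distortion is therefore at most $2.2\,k\alpha/q+1+2r_{\max}$, which is below $2.5\,k\alpha/q$ for large $k$.

Using the altered copy of $Z^n$ affects the outputs in at most $(1+kK^2)\vartheta n$ source letters. For small $\vartheta$, the average $d''$-distortion is thus at most $D-\vartheta$.

Averaging over $s^n$ and choosing the bins proves part (a) for any $\eta<\min\{\alpha^2/c_1^2,\ \alpha/(2J)\}$. ∎

## VI. Converse

We prove Proposition 2(b). Suppose that it fails for some code, and let $M$ be the message. Each constant state sequence has probability $J^{-n}$. Hence, for every $s$, the failure probability given $S^n=(s,\dots,s)$ is below $\eta$.

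Under this conditioning, let $N_s$ be the position of the best entry in the list, and let $\delta_s$ be its expected average $d'$-distortion. Then
$$H(N_s)\le nk\eta,\qquad\delta_s\le D'+6kc_2\eta.\tag{12}$$
Write $V^{(s)}$ for the first $s$ columns of all $n$ source letters, $W_s=(M,V^{(s)})$, and $O_s$ for the $n'=nk$ channel outputs in state $s$. Define
$$I_s=I(M;V_{s+1}^n\,|\,V^{(s)},O_s),\qquad H_U=H(U^{n'}|M,V^{(J)},T_+^{n'}),\qquad W=W_{3q}.$$

*The rate.* Let $\phi(s,O)=H(M|V^{(s)},O)$. Then $\phi(s,O_s)-\phi(s+1,O_s)=I_s$. Since the arrays are independent of the channel outputs,
$$\phi(s,O)=H(M|V^{(s)})-I(W_s;O).$$
Start from $\phi(0,T_-^{n'})\le n(R+1)$ and telescope, changing channels at $s=1$ and at $s=3q$. This gives
$$
\begin{aligned}
n(R+1)&\ge\sum_sI_s+\bigl(I(W_1;L^{n'})-I(W_1;T_-^{n'})\bigr)+\bigl(I(W;T_+^{n'})-I(W;L^{n'})\bigr)+\phi(J,T_+^{n'})\\
&\overset{(a)}=\sum_sI_s+n'\Pi(W)+\bigl(I(W;T_-^{n'}|W_1)-I(W;L^{n'}|W_1)\bigr)+\phi(J,T_+^{n'})\\
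&\overset{(b)}\ge\sum_sI_s+n'\Pi(W)+n'H(U|T_+)-H_U.
\end{aligned}\tag{13}
$$
Here (a) holds because $W_1$ is a function of $W$. Step (b) uses Proposition 1(a) and the inequality $\phi(J,T_+^{n'})\ge I(M;U^{n'}|V^{(J)},T_+^{n'})$.

*The distortion.* For every $\hat v$ we have $\sum_v2^{-d_V(v,\hat v)}\le2$, and the same holds for $d_U$. The conditional entropy of a column, or of $U^k$, given its reproduction is therefore at most its expected distortion plus one.

The best list entry is a function of $(W_s,O_s,N_s)$. Letting bars denote averages over the $n$ positions, we obtain
$$\mathrm E\,\bar d_V\ge k\bar h-I_s/n-1-k\eta\quad\text{in every state},$$
$$\mathrm E\,\bar d_U\ge H_U/n-1-k\eta\quad\text{in every final state}.$$
In a test state, $W_s$ is a function of $W$ and the channel is $L$. If $\eta\le\eta_0$, Proposition 1(c) bounds the expected reward per coordinate by $\Pi(W)+c-\gamma$.

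There are $q$ test states and $q$ final states. Summing over all states, and then using (13) and (7),
$$
\begin{aligned}
\sum_s\delta_s&\ge k\sum_sh(s)-\frac1n\sum_sI_s+k\bigl(1+\gamma-\Pi(W)\bigr)+\frac{H_U}n-(J+1)(1+k\eta)\\
&\ge k(\gamma-11\alpha)-1-(J+1)(1+k\eta).
\end{aligned}
$$
Since $\gamma=40\alpha$ and $JD'=15k\alpha$, comparison with (12) yields
$$14k\alpha\le(6Jc_2+J+1)k\eta+J+2.$$
This is false when $(6Jc_2+J+1)\eta\le\alpha$ and $k$ is large. ∎

## VII. Proofs of the Theorems

### A. Proof of Theorem 2

We remove the dependence of the distortion on $Z$ by making the decoder prove which side-information letter it saw.

Enlarge the source letter to $\tilde Y=(Y,(\pi_z)_{z\in\mathcal Z})$, where the *passwords* $\pi_z$ are independent uniform strings of $p_1$ bits. The new side information is $(Z,\pi_Z)$, except that with a small rational probability $\varepsilon>0$ it is replaced by an independent uniform letter of its alphabet. The joint PMF is then strictly positive.

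A reproduction letter is now $(\hat z,\hat\pi,\hat y)$. Its distortion is $d''(y,\hat z,\hat y)$ if $\hat\pi=\pi_{\hat z}$, and $1$ otherwise. This is a Wyner–Ziv instance, with the same $D$ and $R$.

Suppose the machine halts. Use the code of Proposition 2(a), and copy the observed side information into $(\hat z,\hat\pi)$. The probability of more than $\vartheta n$ replacements is at most $2^n\varepsilon^{\vartheta n}$, and each replacement adds at most one to the total distortion. For small $\varepsilon$ and large $n$, therefore,
$$\Pr[G_n>1]\le2\cdot2^{-nk\eta}.\tag{14}$$

Suppose the machine does not halt. Consider an encoder of rate $R+1$ and lists of size at most $2^{nk\eta}$. The decoder can simulate the replacements, so we may assume that there are none.

Given the side information, the lists for all messages together contain at most $2^{n(R+1+k\eta)}$ sequences, and the unrevealed passwords are independent and uniform. Consider the event that one of these sequences has $\hat z_i\ne Z_i$ and a correct password in at least $\eta n$ positions. Its probability is at most
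$$2^{n(R+2+k\eta-p_1\eta)},$$
which is at most $\frac\eta2J^{-n}$ for all $n$ if $p_1$ is large.

Outside this event, the average distortion of each list entry is at least its average $d''$-distortion minus $\eta$. For each fixed value of the passwords, Proposition 2(b) applies to the $\hat y$-components of the list. Hence
$$\Pr\bigl[\text{all list entries have average distortion above }D+\eta\bigr]\ge\frac\eta2J^{-n}.\tag{15}$$

Take $E_0=\lceil\log J\rceil$ and choose $k$ with $k\eta\ge BE_0$. The theorem follows from (14) and (15). ∎

### B. Proof of Theorem 1

Keep the helper's observation $\tilde Y$ and the side information just constructed. Let $X=(\tilde Y,\Xi)$, where $\Xi$ is an independent uniform string of $p_2$ bits. A guess of a letter consists of a Wyner–Ziv reproduction letter and a string $\hat\xi$. Its distortion is zero if $\hat\xi=\Xi$, and is the Wyner–Ziv distortion otherwise.

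Since $\eta$ and $J$ do not depend on $k$, we can first choose $p_2$ so that
$$2^{1-p_2\eta/2}\le\frac\eta{4J},\qquad\frac{\rho p_2\eta}2\ge B+\log J,$$
and then choose $k\ge p_2$ with $k\eta>\rho p_2$.

If the machine halts, the guesser first tries the Wyner–Ziv reproduction and then runs through all $2^{np_2}$ values of $\hat\xi^n$. By (14),
$$1\le\mathrm E[G_n^\rho]\le1+2\cdot2^{-nk\eta}(2^{np_2}+1)^\rho\longrightarrow1.$$

If it does not halt, consider the first $\lfloor2^{np_2\eta/2}\rfloor$ guesses. They are independent of $\Xi^n$. The probability that one of them matches $\Xi^n$ in at least $\eta n$ positions is at most
$$2^{n(1-p_2\eta/2)}\le\tfrac\eta4J^{-n}.$$
Outside this event, a successful guess among them has Wyner–Ziv distortion at most $D+\eta$. By (15),
$$\Pr\bigl[G_n>2^{np_2\eta/2}\bigr]\ge\tfrac\eta4J^{-n},$$
and hence $\mathrm E[G_n^\rho]\ge\frac\eta42^{nB}$. ∎

## Appendix A

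We prove Lemma 1. Let $\xi_{i,v}=U_{i,v}-\mathrm EU_{i,v}$, a vector of norm at most one in $L^2$. Write $\xi\approx\xi'$ if $|\langle\xi,\xi'\rangle|\ge1-\delta$. This implies $\|\xi\|\ge1-\delta$ and $\|\xi\mp\xi'\|\le\sqrt{2\delta}$ for one choice of sign. Since $(\ell+2)\sqrt{2\delta}\le1/4$,
$$\text{the ends of a chain of between $1$ and $\ell+2$ relations $\approx$ satisfy }|\langle\xi,\xi'\rangle|>1/2.\tag{16}$$

Call an ordered pair $(i,j)$, with $i\ne j$, *bad* if $\beta(C_{ij})=-6\beta^*$. Badness is symmetric. Let $b(i)$ be the number of $j$ for which $(i,j)$ is bad, and let $b=\sum_ib(i)$. Call $i$ *clean* if $b(i)=0$. By (16), if $i\ne j$ and such a chain joins $\xi_{i,e}$ to $\xi_{j,e}$, then $(i,j)$ is bad.

For $a\in\mathcal A$, draw an $a$-edge from $i$ to $j$ if $(i,j)$ is not bad and the pattern of $C_{ij}$ is an $a$-link. Such an edge gives $\xi_{i,a}\approx\xi_{j,e}$ and $\xi_{i,e}\approx\xi_{j,a^{-1}}$. Any two out-neighbors of a vertex therefore form a bad pair, and so do any two in-neighbors. For every $a$-edge $(i,j)$, the degrees in the graph of $a$-edges thus satisfy
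$$\mathrm{out}(i)\le1+b(j),\qquad\mathrm{in}(j)\le1+b(i).\tag{17}$$

We count the $a$-edges that have an unclean endpoint. There are at most $b$ unclean vertices, so by (17) at most $2b$ edges have exactly one unclean endpoint. An edge with two unclean endpoints satisfies
$$1\le\frac{\mathrm{out}(i)}{\mathrm{in}(j)}+\frac{\mathrm{in}(j)}{\mathrm{out}(i)}\le\frac{2b(j)}{\mathrm{in}(j)}+\frac{2b(i)}{\mathrm{out}(i)},$$
and summing shows that there are at most $4b$ of those. All edges with an unclean endpoint, over all $a$, therefore contribute at most $6b\beta^*$ to the total score. The bad pairs contribute $-6b\beta^*$, which cancels this.

By (17), the $a$-edges between clean vertices form a partial injection. Complete it to a permutation of $\mathcal I$ by adding $u_a$ edges, and let $u=\sum_au_a$. This defines an action of the free group on $\mathcal I$.

Call $j$ *regular* if the paths from $j$ spelled by the words of $\mathcal B$ use no added edge. At most $\ell|\mathcal B|u=Au$ vertices are irregular. For regular $j$ and a reduced word $w=a_1\cdots a_m\in\mathcal B$, whose letters are generators or their inverses, the links give
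$$\xi_{j,w}\approx\xi_{ja_1,\,a_2\cdots a_m}\approx\dots\approx\xi_{jw,e}.$$

Now let $(i,j)$ be a $t$-edge between clean vertices, with $j$ regular and with pattern $Q$. Then $\xi_{i,t}\approx\xi_{j,e}$, and we claim that $Q(t,w)\neq0$ exactly when $jw=j$.

- If $Q(t,w)\ne0$, then $\xi_{j,e}\approx\xi_{i,t}\approx\xi_{j,w}\approx\dots\approx\xi_{jw,e}$. Since $j$ is clean, $jw=j$.
- If $jw=j$, then a chain joins $\xi_{i,t}$ to $\xi_{j,w}$, so $Q(t,w)\ne0$ by (16).

The $\tau$-term of this edge is therefore $\tau(\{w\in\mathcal B:jw=j\})$. Since the action has value at most $1-\gamma_0$, the edges between clean vertices contribute at most
$$A\sum_a(|\mathcal I|-u_a)+|\mathcal I|(1-\gamma_0)+Au=|\mathcal I|(\beta^*-\gamma_0).$$
All remaining pairs have score zero. ∎

## Appendix B

We prove Lemma 2. Throughout, the entries of $m,m',C$ lie in $[-1,1]$, and $|\cdot|$ is the Euclidean norm. The increment in the definition of $\Delta_F(m,x,\mu)$ has mean zero and second moment $|x|^2/(1-\mu^2)$. Hence $\Delta_F\ge0$ for convex $F$, and $\Delta_F=O(|x|^2)$ when the Hessian of $F$ is bounded on the relevant domain and $|\mu|\le\frac12$.

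*Step 1: Expressing the score through convex functions.* Identify $\mathcal K$ with $\{1,\dots,K\}$, and choose an integer $M$ with $M^2\delta^2\ge8\beta^*$. Let
$$v_0=M(1,3,\dots,3^{K-1}),\qquad v_l=Me_l\quad(1\le l\le K),$$
where the $e_l$ are the standard basis vectors. Put $S(C)=\sum_{l=0}^K|Cv_l|^2$. With $\beta_0=\beta$ and $\beta_l=0$ for $l\ge1$, define the even convex functions
$$f_l^0(x)=\max_Q\bigl(\beta_l(Q)+2\langle x,Qv_l\rangle-|Qv_l|^2\bigr)=|x|^2+\max_Q\bigl(\beta_l(Q)-|x-Qv_l|^2\bigr).$$

Distinct points $Qv_l$ are at least $M$ apart, and $Qv_0$ determines $Q$. The scores span a range of at most $7\beta^*\le M^2/2$. Therefore, within distance $M/4$ of $Qv_l$, the maximum is attained at $Q$ and $f_l^0$ is affine.

Let $f_l$ be the convolution of $f_l^0$ with an even, twice continuously differentiable, piecewise polynomial probability density of small support. Choose the support so small that $f_l=f_l^0$ within distance $M/8$ of each $Qv_l$ and $\sum_l\|f_l-f_l^0\|_\infty\le1$. Each $f_l$ is even, convex, nonnegative, and Lipschitz. It has a bounded Hessian and vanishes on the unit ball.

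Define
$$\chi(C)=\sum_lf_l(Cv_l)-S(C).$$
If $C$ is entrywise within $\delta$ of a pattern $Q$, then $|(C-Q)v_l|\le M/8$ for every $l$, so $\chi(C)=\beta(Q)-S(C-Q)$. Otherwise $\chi(C)\le\beta^*-M^2\delta^2+1\le-6\beta^*$. Thus
$$\chi(C)\le\beta(C)\ \text{ for all }C,\qquad\chi(Q)=\beta(Q)\ \text{ for all patterns }Q.\tag{18}$$
Fix a rational $\eta'>0$ with $3\eta'\max_QS(Q)\le\gamma_0/(8K^2)$.

*Step 2: The measure $\nu_L$.* We assign a different scale to each $f_l$. For a small rational $\zeta>0$, let $\lambda_l=\zeta^{2l+2}$ and $\varrho=\zeta\lambda_K$, and define
$$\nu_L(\lambda_lv_l)=\zeta^{-l}\lambda_l^{-2},\qquad g(m)=\sum_l\zeta^l\lambda_l^2\,f_l(m/\lambda_l).$$
With $\mu_j=\lambda_j\langle v_j,m'\rangle=O(\zeta)$,
$$\Gamma^g_{\nu_L}(m,m',C)=\sum_{l,j}\zeta^{l-j}\Bigl(\frac{\lambda_l}{\lambda_j}\Bigr)^2\Delta_{f_l}\Bigl(\frac m{\lambda_l},\,\frac{\lambda_j}{\lambda_l}Cv_j,\,\mu_j\Bigr).$$
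The $(l,j)$ term is nonnegative and is $O(\zeta^{l-j})S(C)$. When $|m|\le\varrho$ and $\zeta$ is small, the terms behave as follows.

- Those with $j<l$ are $O(\zeta)S(C)$.
- Those with $j>l$ vanish, because all arguments of $f_l$ lie in the unit ball.
- The term with $j=l$ differs from $f_l(Cv_l)$ by $O(\zeta)S(C)$. Indeed, both vanish if $|Cv_l|\le1/4$. Otherwise $S(C)\ge1/16$, and the claim follows because $f_l$ is Lipschitz and $|m/\lambda_l|\le\zeta$.

We can thus fix $\zeta$, and then a constant $c_3$, so that
$$\Gamma^g_{\nu_L}\le\sum_lf_l(Cv_l)+\eta'S(C)\ \text{ if }|m|\le\varrho,\qquad\Gamma^g_{\nu_L}\le c_3S(C)\ \text{ for all }m.\tag{19}$$
Keeping only the diagonal terms also gives
$$\Gamma^g_{\nu_L}(0,0,C)\ge\sum_lf_l(Cv_l).\tag{20}$$

*Step 3: The measure $\nu_T$ and the function $F$.* For a large integer $\omega$ and a small rational $\theta>0$, put
$$F(m)=g(m)+\frac1\omega\Bigl(|m|^2+\frac{c_3}{2\varrho^2}|m|^4\Bigr),\qquad\nu_T(\theta v_l)=\frac{(1+2\eta')\,\omega}{\theta^2}\quad(0\le l\le K).$$
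Choose $\omega\ge2\zeta^{-K}$, which gives (i), and so large that $\Gamma^F_{\nu_L}\le\Gamma^g_{\nu_L}+\eta'S(C)$.

The inequality $|m+y|^4\ge|m|^4+4|m|^2\langle m,y\rangle+2|m|^2|y|^2$ and the convexity of $g$ give
$$\Gamma^F_{\nu_T}(m,m',C)\ge(1+2\eta')\Bigl(1+\frac{c_3|m|^2}{\varrho^2}\Bigr)S(C).$$
Combine this with (19). For $|m|\le\varrho$ we get $\Gamma^F_{\nu_L}-\Gamma^F_{\nu_T}\le\chi(C)$. For $|m|>\varrho$ we get $\Gamma^F_{\nu_L}-\Gamma^F_{\nu_T}\le-S(C)\le\chi(C)$. By (18), this proves (ii).

Finally, $g$ vanishes near the origin. For small $\theta$ and every pattern $Q$, therefore,
$$\Gamma^F_{\nu_T}(0,0,Q)=(1+2\eta')\sum_l\Bigl(|Qv_l|^2+\frac{c_3\theta^2}{2\varrho^2}|Qv_l|^4\Bigr)\le(1+3\eta')S(Q).$$
Together with (18), (20), and the choice of $\eta'$, this proves (iii). All the Lipschitz and Hessian bounds used above are computable, and hence so are the parameters. ∎
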